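\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand\bz{\bar{z}}
\newcommand\Zb{\mathbb{Z}}
\newcommand\Rb{\mathbb{R}}
\newcommand\Vc{\mathcal{V}}
\newcommand\Rc{\mathcal{R}}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\bf\Large Weyl remainder and number variance\\[1mm] of pseudointegrable billiards}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the Laplacian on a translation surface or in a right-angled polygon, possibly pierced by Aharonov-Bohm vortices. It is proved that, for almost every area-preserving stretch of any such billiard, the remainder in Weyl's law at energy $E$ has mean square $O(E^{1/2})$, and the number of levels in a window of length $L\geq1$ has variance $O(L)$, both up to a power of $\ln E$. Thus Hardy's conjecture holds in mean square for these non-integrable systems, and Weyl's law holds in almost all windows of polylogarithmic length.
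\end{abstract}

\section{Introduction}
Since the work of Richens and Berry \cite{rb}, pseudointegrable billiards have served as the basic models of quantum motion that is neither integrable nor chaotic. Much studied examples are the L-shaped table, the barrier billiard \cite{giraud}, the rectangle with an Aharonov-Bohm (AB) flux \cite{bgs}, and the translation surfaces obtained by unfolding such tables. Periodic orbit theory \cite{berry,bgs} predicts that the variance of the number of levels in $[E,E+L]$ grows linearly in $L$ and saturates at the order $E^{1/2}$. The remainder in the two-term Weyl law should therefore have typical size $E^{1/4}$, as in Hardy's conjecture for the circle problem.

Rigorous results of this precision concern integrable systems, whose levels are labeled by lattice points. They include the mean square of the remainder for flat tori \cite{cramer,hiw,pt} and Liouville surfaces \cite{kms}, and the number variance \cite{bl} and pair correlation \cite{emm,sarnak} for tori. For general polygons the remainder is $O(E^{1/2})$ \cite{fedosov}, and in fact $o(E^{1/2})$ \cite{vassiliev}. Long-time propagation gains a small power of $E$ under suitable dynamical hypotheses \cite{ivrii}. Riesz means are treated in \cite{cms,fl}, and equidistribution of eigenfunctions in \cite{mr}. The obstacle to further progress is diffraction. A beam with wave number $k=\sqrt E$ spreads enough to hit a vertex after a length of order $k^{1/3}$, so geometrical optics resolves the spectrum only down to $L\sim E^{1/3}$.

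Here we prove both predicted upper bounds, up to logarithms, for almost every stretch of an arbitrary translation surface or right-angled polygon with arbitrary AB fluxes. The mean square of the remainder is $O(E^{1/2}\ln^{\gamma}E)$, and the number variance is $O(L\ln^{\gamma}E)$ for all $L\geq1$, that is, down to the mean level spacing. To our knowledge, neither estimate was available for a pseudointegrable billiard.

Our starting point is the method by which Lisovyy \cite{lisovyy} computed the AB resolvent on the Poincar\'e disk. He wrote the radial waves as contour integrals of elementary waves, which turns the sum over angular momenta into a geometric series. In flat space the denominator of this series is cancelled by the total momentum. Consequently, momentum commutes with the resolvent of the whole billiard up to an operator of finite rank. This exact statement takes the place of a multiple diffraction expansion. It lets us split the counting function into about $k$ pieces, attached to different directions of motion, whose fluctuations are almost orthogonal as functions of the stretch.

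Section~2 fixes the notation, and Section~3 establishes the finite rank property. The splitting is constructed in Section~4. The main result, formulas (\ref{main1})--(\ref{main2}), is derived in Section~5. Two auxiliary estimates are proved in the appendices.

\section{Pseudointegrable Hamiltonians}
\subsection{Basic definitions}
Let $X$ be a compact connected translation surface, i.e. a finite union of plane polygons whose sides are glued in pairs by translations. Fix a finite set $Z\subset X$ containing all conical points. The angle at $p\in Z$ is $2\pi q_p$ with an integer $q_p\geq1$. Wave functions are sections of a flat Hermitian line bundle over $X\backslash Z$, whose holonomies around the points of $Z$ describe the AB fluxes. Locally these sections are ordinary functions, on which $\partial_x$ and $\partial_y$ act as usual.

Let $\Vc$ be the $H^1$-closure of the smooth sections with compact support in $X\backslash Z$. For $a=(\alpha,\beta)$ with $\alpha,\beta>0$, the form
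\[
\alpha\|\partial_xu\|^2+\beta\|\partial_yu\|^2,\qquad u\in\Vc,
\]
defines a self-adjoint operator $H_a$ in $L^2$. We write $H=H_{(1,1)}$. For $a=(e^{\tau},e^{-\tau})$ one obtains the Hamiltonian of the billiard stretched by the map $(x,y)\mapsto(e^{-\tau/2}x,e^{\tau/2}y)$.

By a right-angled polygon we mean a bounded connected polygon with horizontal and vertical sides. Holes, slits and finitely many interior vortices are allowed, and the boundary condition is Dirichlet or Neumann. Four reflected copies of the polygon form a translation surface $X$, to which the line bundle is pulled back. The Dirichlet (Neumann) problem is the restriction of $H_a$ to the sections that are odd (even) under both reflections. The word ``billiard'' will cover both surfaces and polygons.

Let $N_{\tau}(E)$ be the number of eigenvalues below $E$ of the stretched billiard, $A$ its area and $\ell_{\tau}$ its perimeter. Slits are counted twice, and $\ell_\tau=0$ for a surface. The Weyl remainder is
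\[
R_{\tau}(E)=N_{\tau}(E)-\frac{A}{4\pi}\,E\pm\frac{\ell_{\tau}}{4\pi}\,\sqrt E ,
\]
with the upper sign for the Dirichlet condition. We want to estimate its mean square and the number variance,
\begin{align}
\label{defm} M_{\tau}(E)&=\frac1E\int_E^{2E}R_{\tau}(E')^2\,dE',\\
\label{defs} \Sigma^2_{\tau}(E,L)&=\frac1E\int_E^{2E}\bigl(R_{\tau}(E'+L)-R_{\tau}(E')\bigr)^2\,dE'.
\end{align}
Neumann bracketing on a triangulation whose vertices include $Z$ gives the crude bound $N_{\tau}(E)\leq C(1+E)$, locally uniformly in $\tau$.

\subsection{A linear pencil}
The kernel of $H_a$ consists of the parallel sections. It has dimension at most one and does not depend on $a$. Let $\Vc_0\subset\Vc$ be its $L^2$-orthogonal complement, with the inner product $\langle u,v\rangle_1=\langle\nabla u,\nabla v\rangle$. Define self-adjoint operators $T$ and $G$ on $\Vc_0$ by
\begin{equation}\label{tg}
\langle Tu,v\rangle_1=\langle\partial_yu,\partial_yv\rangle,\qquad
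\langle Gu,v\rangle_1=\langle u,v\rangle .
\end{equation}
Then $0\leq T\leq1$, and $G=H^{-1}$ is Hilbert-Schmidt. One should think of $T$ as the squared sine of the direction of motion. In the case of a polygon, $T$ and $G$ commute with the reflections, and from Section~4 on we restrict them to the odd or even subspace.

Fix a large number $k$. By the variational principle, the number $N(a)$ of non-zero eigenvalues of $H_a$ below $k^2$ equals the number of negative eigenvalues of
\begin{equation}\label{pencil}
\alpha(1-T)+\beta T-k^2G .
\end{equation}
In the coordinates
\begin{equation}\label{coord}
a=s^{-2}(e^{\tau},e^{-\tau}),\qquad s>0,
\end{equation}
one has $N(a)=N_{\tau}(k^2s^2)$, apart from a possible zero mode. Averaging over the energy and the stretch thus amounts to integration over $a$.

Fix also $\tau_0>0$ and a closed rectangle $\Omega$ in the open positive quadrant, whose interior contains the set $\{1\leq s\leq2,\ |\tau|\leq\tau_0\}$. We write $F\lesssim F'$ if $F\leq CF'$, where $C$ depends only on the billiard and on $\Omega$. We write $F\preceq F'$ if $F\lesssim F'\ln^{\gamma}k$ with an absolute constant $\gamma$.

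\section{Momentum and the resolvent}
\subsection{One-vortex resolvent}
Consider first the plane $z=re^{i\varphi}$ with a single vortex. Wave functions acquire the factor $e^{2\pi i\nu}$, $0<\nu<1$, on going around the origin. For $r>r'$ the kernel of $(H+1)^{-1}$ is
\begin{equation}\label{radial}
\mathcal G(z,z')=\frac1{2\pi}\sum_{l\in\Zb+\nu}K_l(r)\,I_{|l|}(r')\,e^{il(\varphi-\varphi')}.
\end{equation}
We sum this series as in \cite[Section~4]{lisovyy}. The horocyclic waves used there are replaced by the plane waves
\[
\Psi(z,\theta)=\exp\Bigl(-\tfrac12\bigl(ze^{-\theta}+\bz e^{\theta}\bigr)\Bigr),
\]
whose use in diffraction theory goes back to Sommerfeld \cite{sommerfeld}. The standard integrals for Bessel functions \cite[\S6.22]{watson} give, for all real $l$,
\begin{align}
\label{intk} w_l(z):=K_l(r)e^{il\varphi}&=\frac12\int_{\mathrm{Im}\,\theta=\varphi}\Psi(z,\theta)\,e^{l\theta}\,d\theta,\\
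\label{inti} I_{\pm l}(r')e^{-il\varphi'}&=\frac1{2\pi i}\int_{C_{\pm}}\Psi(-z',\theta')\,e^{-l\theta'}\,d\theta'.
\end{align}
The contour $C_{\pm}$ comes horizontally from $\pm\infty+i(\varphi'-\pi)$, goes up along the line $\mathrm{Re}\,\theta'=\pm b$, and leaves horizontally for $\pm\infty+i(\varphi'+\pi)$. The number $b>0$ is arbitrary.

Substitute these integrals into (\ref{radial}), using $C_+$ for $l>0$ and $C_-$ for $l<0$, and take $b=|\mathrm{Re}\,\theta|+1$. Both geometric series then converge. Since $\cosh b\leq3\cosh\mathrm{Re}\,\theta$, the integrals converge absolutely for $r>3r'$, and we obtain
\begin{equation}\label{summed}
\mathcal G(z,z')=\frac1{8\pi^2i}\int_{\mathrm{Im}\,\theta=\varphi}\!\!d\theta\,
\Bigl(\int_{C_+}-\int_{C_-}\Bigr)d\theta'\;
\Psi(z,\theta)\Psi(-z',\theta')\,\frac{e^{\nu(\theta-\theta')}}{1-e^{\theta-\theta'}}\,.
\end{equation}

\subsection{Factorization}
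The operators $\partial_z+\partial_{z'}$ and $\partial_{\bz}+\partial_{\bz'}$ multiply the integrand of (\ref{summed}) by
\[
-\tfrac12e^{-\theta}\bigl(1-e^{\theta-\theta'}\bigr)\qquad\text{and}\qquad
\tfrac12e^{\theta'}\bigl(1-e^{\theta-\theta'}\bigr),
\]
respectively. In both cases the denominator cancels, and the double integral becomes a product of the integrals (\ref{intk})--(\ref{inti}). Using $I_{-\mu}-I_{\mu}=\frac2{\pi}\sin\pi\mu\,K_{\mu}$, one finds
\begin{align}
\label{fac1}(\partial_z+\partial_{z'})\,\mathcal G(z,z')&=\frac{\sin\pi\nu}{2\pi^2}\;w_{\nu-1}(z)\,\overline{w_{\nu}(z')},\\
\label{fac2}(\partial_{\bz}+\partial_{\bz'})\,\mathcal G(z,z')&=\frac{\sin\pi\nu}{2\pi^2}\;w_{\nu}(z)\,\overline{w_{\nu-1}(z')}.
\end{align}
By real analyticity these identities extend to all $z\neq z'$. They also hold across the diagonal in the sense of distributions, because there $\mathcal G$ differs by a smooth function from the translation invariant kernel $K_0(|z-z'|)/2\pi$. Note that $w_{\nu}$ and $w_{\nu-1}$ are square integrable.

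Now introduce, on the domain of $H$, the form
\begin{equation}\label{omega}
\omega(u,v)=\langle\partial_yu,Hv\rangle+\langle Hu,\partial_yv\rangle .
\end{equation}
As $\partial_y$ is skew-symmetric on $\Vc$, one may replace $H$ by $H+1$ here. Hence $\omega(\mathcal Gf,\mathcal Gg)$ is a bounded form on $L^2$. On test functions supported away from the origin its kernel is $(\partial_y+\partial_{y'})\mathcal G$. By (\ref{fac1})--(\ref{fac2}), the form $\omega$ has rank at most two. For $\nu=0$ it vanishes.\vspace{0.1cm}

\noindent\textbf{Remark}. Factorized derivatives of Green functions are familiar in the theory of isomonodromic deformations \cite{palmer,smj}. The finite deficiency indices of the Cauchy-Riemann operators on a translation surface \cite{forni} are a related phenomenon.

\subsection{Several vertices}
Let us return to $X$ and define $\omega$ by (\ref{omega}). If $u$ or $v$ vanishes near $Z$, interior regularity and integration by parts give $\omega(u,v)=0$. Therefore
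\[
\omega(u,v)=\sum_{p\in Z}\omega(\zeta_pu,\zeta_pv),
\]
where the $\zeta_p$ are cutoff functions with small disjoint supports, equal to $1$ near $p$. Each term can be computed on an infinite cone of angle $2\pi q_p$. The rotation of this cone by $2\pi$ commutes with $\partial_x$ and $\partial_y$, and its $q_p$ eigenspaces are copies of the one-vortex problem. Hence $\omega$ has rank at most $2\sum q_p$.

Extend $G=H^{-1}$ to $L^2$, setting it equal to zero on $\ker H$, and define an operator $B$ of finite rank by $\langle Bf,g\rangle=\omega(Gf,Gg)$. Since $\partial_y\Vc$ is orthogonal to $\ker H$, this definition means that $\partial_yGu=G\partial_yu+Bu$ for $u\in\Vc$. It follows from (\ref{tg}) that
\begin{align*}
\langle[T,G]u,v\rangle_1&=\langle\partial_yGu,\partial_yv\rangle-\langle\partial_yu,\partial_yGv\rangle\\
&=\langle Bu,\partial_yv\rangle-\langle\partial_yu,Bv\rangle .
\end{align*}
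We arrive at the relation on which the rest of the paper is based:
\begin{equation}\label{rank}
\mathrm{rank}\,[T,G]\leq n_0:=4\sum_{p\in Z}q_p\,.
\end{equation}

\section{Decomposition over directions}
\subsection{Cutting the spectrum of $T$}
Denote by $P_I$ the spectral projection of $T$ for an interval $I$. All operator norms in this section refer to $\Vc_0$. We first show that $G$ couples the two sides of a point $c\in(0,1)$ essentially through an operator of small rank. The argument is the rational approximation method for Sylvester equations, see \cite{bt}.

Put $P_+=P_{[c,1]}$, $P_-=1-P_+$ and $T_{\pm}=\pm(T-c)P_{\pm}\geq0$. For $Y=P_+GP_-$, the operator
\[
T_+Y+YT_-=P_+[T,G]P_-
\]
has rank at most $n_0$. For $\rho_b(x)=(x-b)/(x+b)$ with $b>0$ one has
\[
Y-\rho_b(T_+)Y\rho_b(T_-)=2b\,(T_++b)^{-1}(T_+Y+YT_-)(T_-+b)^{-1}.
\]
Thus $Y$ differs by rank at most $n_0$ from $Y'=\rho_b(T_+)Y\rho_b(T_-)$. The operator $T_+Y'+Y'T_-$ again has rank at most $n_0$, so the step can be repeated. Apply it $n$ times with each of the values $b=1,\frac12,\ldots,2^{1-n}$. The product of the functions $\rho_b$ used is bounded in modulus by $1$ on $[0,1]$ and by $3^{-n}$ on $[2^{-n},1]$. Consequently, there is an operator $Y_0$ of rank at most $n_0n^2$ such that
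\begin{equation}\label{cut}
\|P_+GP_--Y_0\|\leq\|P_{[c,c+2^{-n})}G\|+3^{-n}\|G\|.
\end{equation}

Choose an integer $d$ with $k\leq2^d<2k$, and set $n=30d$. For $0<j<2^d$, divide the interval $\bigl[2^{-d}j,2^{-d}(j+\frac12)\bigr)$ into intervals $I$ of length $2^{-n}$. The squared Hilbert-Schmidt norms of the operators $P_IG$ add up to at most $\|G\|^2_{HS}$. We can therefore choose the left endpoint $c_j$ of one of them so that, for $c=c_j$, the right side of (\ref{cut}) is $O(k^{-14})$.

\subsection{Dyadic splitting}
The points $c_j$ divide $[0,1]$ into $2^d$ intervals, closed on the left, with lengths between $2^{-d-1}$ and $2^{-d+1}$. We call them \emph{leaves}. Merging neighbours in pairs produces a binary tree of intervals of depth $d$, with root $[0,1]$. Every interval $I$ of the tree other than a leaf is the union of two children $I'$ and $I''$.

The operator $G$ is the sum of the blocks $P_IGP_I$ over the leaves, and of the blocks $P_{I''}GP_{I'}$ and their adjoints over the remaining intervals. We modify it in the manner of hierarchical matrices \cite{hackbusch}:
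\begin{itemize}
\item replace $P_{I''}GP_{I'}$ by $P_{I''}Y_0P_{I'}$, where $Y_0$ corresponds to the point separating $I'$ from $I''$, and do the same with the adjoint block;
\item in the block of each leaf, replace the eigenvalues below $k^{-10}$ by zero.
\end{itemize}
This gives a self-adjoint operator $\tilde G$ of rank $O(k^{11})$ with $\|G-\tilde G\|\lesssim k^{-10}$. Next, subdivide the leaves into $O(k^8)$ intervals of length at most $k^{-8}$. Let $\tilde T$ be obtained from $T$ by rounding down to their left endpoints.

The components of $\mathrm{Ran}\,\tilde G$ in the eigenspaces of $\tilde T$ span a space $\mathcal F$ of dimension $O(k^{19})$. It is invariant under $\tilde T$, $\tilde G$ and the projections $P_I$ of the tree. For an interval $I$ of the tree and \emph{any} $a\in\Rb^2$, let $N_I(a)$ be the number of negative eigenvalues of the matrix
\begin{equation}\label{mi}
\mathcal M_I(a)=P_I\bigl(\alpha(1-\tilde T)+\beta\tilde T-k^2\tilde G\bigr)P_I\qquad\text{on }P_I\mathcal F .
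\end{equation}
This function is bounded by $\dim\mathcal F$ and does not increase with $\alpha$ or $\beta$. For $\alpha,\beta>0$ the restriction to $\mathcal F$ is immaterial, since the pencil is positive on $\mathcal F^{\perp}$.

On $\Omega$ the modified pencil differs from (\ref{pencil}) in norm by at most $\varepsilon=Ck^{-8}$. Adding $\varepsilon$ to (\ref{pencil}) is the same as adding $(\varepsilon,\varepsilon)$ to $a$. Hence $N_{[0,1]}(a)$ and $N(a)$ both lie between $N(a+(\varepsilon,\varepsilon))$ and $N(a-(\varepsilon,\varepsilon))$. As $N$ is monotone and $N\lesssim k^2$, we get
\begin{equation}\label{approx}
\|N-N_{[0,1]}\|^2_{L^2(\Omega)}\lesssim\varepsilon k^4\lesssim1 .
\end{equation}

For an interval which is not a leaf, put $S_I=N_I-N_{I'}-N_{I''}$. The matrix $\mathcal M_I$ differs from $\mathcal M_{I'}\oplus\mathcal M_{I''}$ by rank at most $2n_0n^2$. Therefore
\begin{equation}\label{split}
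N_{[0,1]}=\sum_{\text{leaves}}N_I+\sum_{\text{other }I}S_I,\qquad |S_I|\lesssim\ln^2k\quad\text{on }\Rb^2 .
\end{equation}

A leaf selects so narrow a range of directions that its levels are about as sparse as those of a one-dimensional system. To state this precisely, let $c$ be the left endpoint of the leaf $I$ and put
\[
m_I=\bigl(\min(c,1-c)+k^{-1}\bigr)^{-1/2}.
\]
It is shown in Appendix~A that, for $a,a+h\in\Omega$ and $|h|\leq1/k$,
\begin{equation}\label{leaf}
N_I(a)\preceq k\,m_I,\qquad |N_I(a+h)-N_I(a)|\preceq m_I .
\end{equation}
Summation over the leaves gives
\begin{equation}\label{msum}
\sum m_I\lesssim k,\qquad \sum m_I^2\lesssim k\ln k .
\end{equation}

\subsection{Fourier support}
If $\tilde T$ and $\tilde G$ commuted, $N_I$ would be a sum of indicator functions of half-planes with normals $(1-c,c)$, $c\in\bar I$. Its Fourier transform $\hat N_I(p)=\int N_I(a)e^{-ip\cdot a}da$ would then be supported in the double cone
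\[
\Gamma_I=\bigl\{\lambda\,(1-c,c)\;\big|\;\lambda\in\Rb,\ c\in\bar I\,\bigr\}.
\]
Let us show that this conclusion needs no commutativity. (Related support properties occur in the Weyl calculus \cite{anderson} and for tracial joint spectral measures \cite{heinavaara}.)

For $\epsilon>0$ set $F_{\epsilon}(a)=\mathrm{Tr}\,\ln(\mathcal M_I(a)+i\epsilon)$, with the principal branch of the logarithm. Let $e\in\Rb^2$ satisfy $e_1(1-c)+e_2c>0$ for all $c\in\bar I$. Then $\mathcal M_I(a+\lambda e)=\mathcal M_I(a)+\lambda V$ with $V>0$. For $\mathrm{Im}\,\lambda\geq0$, all eigenvalues of $\mathcal M_I(a+\lambda e)+i\epsilon$ have imaginary part at least $\epsilon$. Hence $F_{\epsilon}(a+\lambda e)$ is holomorphic in the upper half-plane of $\lambda$, and grows at most logarithmically in $a$ and $\lambda$. By the Paley-Wiener theorem, $\hat F_{\epsilon}$ is supported in the half-plane $p\cdot e\geq0$.

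The intersection of these half-planes over all admissible $e$ is one half of $\Gamma_I$. The Fourier transform of $\mathrm{Im}\,F_{\epsilon}$ is therefore supported in $\Gamma_I$. As $\epsilon\to0$, the functions $\mathrm{Im}\,F_{\epsilon}$ converge boundedly to $\pi N_I$ outside the zero set of the polynomial $\det\mathcal M_I(a)$. This polynomial is not identically zero, since it is positive for large $\alpha=\beta$. We conclude that
\begin{equation}\label{support}
\mathrm{supp}\,\hat N_I\subset\Gamma_I,\qquad \mathrm{supp}\,\hat S_I\subset\Gamma_I .
\end{equation}

\section{Weyl remainder and number variance}
\subsection{Almost orthogonality}
In this section $\|\cdot\|$ is the norm of $L^2(\Rb^2,da)$, and $\Delta_hF(a)=F(a+h)-F(a)$, where $|h|\leq1/k$. Choose a cutoff $\chi$, supported in the interior of $\Omega$ and equal to $1$ for $1\leq s\leq2$, $|\tau|\leq\tau_0$. We take it in the Gevrey class of order two, so that $|\hat\chi(p)|\leq C\exp(-|p|^{1/2}/C)$. In the coordinates (\ref{coord}), put
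\[
\Rc(a)=\chi(a)\bigl(R_{\tau}(k^2s^2)-W_0\bigr).
\]
Here $W_0$ is the constant contributed to the counting function by the corners and vortices. It is defined in Appendix~B.

Let $\Pi$ be the Fourier projection onto $|p|\geq\sigma k$. Appendix~B shows that $\|(1-\Pi)\Rc\|\lesssim1$ for a sufficiently small fixed $\sigma>0$. The difference $\Rc-\chi N$ is smooth and compactly supported, and each of its derivatives is $O(k^2)$. Its image under $\Pi$ is therefore negligible. Together with (\ref{approx}), this gives
\begin{equation}\label{reduce}
\bigl\|\Rc-\Pi\bigl(\chi N_{[0,1]}\bigr)\bigr\|\lesssim1 .
\end{equation}

Consider the terms of (\ref{split}) at one fixed depth of the tree, and denote them by $F_I$. Let $\chi^{\flat}$ be obtained from $\chi$ by a smooth Fourier cutoff to $|p|\leq\ln^3k$, equal to $1$ on the concentric disk of half this radius. Then $\|\chi-\chi^{\flat}\|$ decays faster than any power of $k$. The $F_I$ are polynomially bounded in $k$ and there are $O(k)$ of them, so $\chi$ and $\chi^{\flat}$ may be interchanged at negligible cost.

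By (\ref{support}), the Fourier transform of $\chi^{\flat}F_I$ is supported within distance $\ln^3k$ of $\Gamma_I$. The intervals at a given depth are disjoint and have length at least $1/(4k)$. Hence a point with $|p|\geq\sigma k$ belongs to $O(\ln^3k)$ of these supports, and Plancherel's formula yields
\begin{equation}\label{orth}
\Bigl\|\Delta_h\Pi\sum_I\chi F_I\Bigr\|^2\preceq1+\sum_I\|\Delta_h(\chi F_I)\|^2 .
\end{equation}

To estimate the right side we use monotonicity. If $F\geq0$ does not increase with $\alpha$ or $\beta$, the integral of $|\Delta_hF|$ over the set where $a,a+h\in\Omega$ is $O(|h|\sup_{\Omega}F)$. For a leaf, this and (\ref{leaf}) give
\[
\|\Delta_h(\chi N_I)\|^2\preceq m_I\cdot|h|\,k\,m_I+|h|^2k^2m_I^2\lesssim k|h|\,m_I^2 .
\]
By (\ref{msum}), the sum over the leaves is $\preceq k^2|h|$. For any other interval, the bound on $S_I$ in (\ref{split}) gives
\[
\|\Delta_h(\chi S_I)\|^2\preceq|h|\Bigl(1+\sup_{\Omega}N_I+\sup_{\Omega}N_{I'}+\sup_{\Omega}N_{I''}\Bigr).
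\]
Splitting $N_I$ down to the leaves shows that $\sup_{\Omega}N_I\preceq k\sum m_J$, where $J$ runs over the leaves contained in $I$. So the sum over one depth is again $\preceq k^2|h|$. There are only $O(\ln k)$ depths, and (\ref{reduce})--(\ref{orth}) lead to
\begin{equation}\label{besov}
\|\Delta_h\Rc\|^2\preceq1+k^2|h|\qquad\text{for }|h|\leq1/k .
\end{equation}

\subsection{Mean square estimates}
For $|p|\geq\sigma k$, the average of $|e^{ip\cdot h}-1|^2$ over the disk $|h|\leq1/k$ is bounded below by a positive constant. Therefore (\ref{besov}) implies $\|\Pi\Rc\|^2\preceq k$, and so $\|\Rc\|^2\preceq k$. With $E=k^2$, this gives
\begin{equation}\label{av1}
\int_{-\tau_0}^{\tau_0}M_{\tau}(E)\,d\tau\preceq E^{1/2}.
\end{equation}

Now let $1\leq L\leq E^{1/2}$ and $\delta=L/E\leq1/k$. A shift of the energy by $L$ corresponds to the map $\Phi_{\delta}:(s^2,\tau)\mapsto(s^2+\delta,\tau)$. Let $\Rc_{\delta}$ be the convolution of $\Rc$ with a standard mollifier supported in $|h|\leq\delta$. By (\ref{besov}),
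\[
\|\Rc-\Rc_{\delta}\|^2+\delta^2\|\nabla\Rc_{\delta}\|^2\preceq L .
\]
On the region $1\leq s^2\leq2$, $|\tau|\leq\tau_0$, the maps $\Phi_{\delta'}$ with $0\leq\delta'\leq\delta$ have Jacobians close to $1$ and bounded derivatives in $\delta'$. Hence the squared $L^2$-norm of $\Rc\circ\Phi_{\delta}-\Rc$ over this region is $\preceq L$, that is,
\begin{equation}\label{av2}
\int_{-\tau_0}^{\tau_0}\Sigma^2_{\tau}(E,L)\,d\tau\preceq L .
\end{equation}

It remains to remove the integration over $\tau$. Apply Chebyshev's inequality to (\ref{av1})--(\ref{av2}) for $E=2^m$ and $L=2^j\leq E^{1/2}$, allowing an extra factor $m^3$. For given $m$ the exceptional set of $\tau$ has measure $O(m^{-2})$. By the Borel-Cantelli lemma, almost every $\tau$ satisfies the resulting bounds for all large $m$.

For such $\tau$ the bound on $M_{\tau}$ extends to all $E$ by a dyadic covering, and it implies $\Sigma_\tau^2(E,L)\preceq E^{1/2}$ for all $L\leq E$. An increment of $R_{\tau}$ over an integer length $L$ is a sum of $O(\ln E)$ increments over dyadic lengths not exceeding $L$, which costs another power of $\ln E$. Finally, $N_{\tau}$ is monotone and the Weyl terms have bounded derivative for $E\geq1$. The increment over a non-integer length therefore lies, up to $O(1)$, between those over the two neighbouring integers.

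Since $\tau_0$ was arbitrary, we have proved our main result. \emph{There is an absolute constant $\gamma$ with the following property. For every translation surface or right-angled polygon, with any AB fluxes, and for almost every $\tau\in\Rb$, there is a constant $C$ such that}
\begin{align}
\label{main1} M_{\tau}(E)&\leq C\,E^{1/2}\ln^{\gamma}E,\\
\label{main2} \Sigma^2_{\tau}(E,L)&\leq C\,\min\bigl(L,E^{1/2}\bigr)\ln^{\gamma}E
\end{align}
\emph{for all $E\geq2$ and $1\leq L\leq E$.}

The powers of $E$ and $L$ cannot be lowered in this class of billiards, since they are attained by rectangles (cf.~\cite{bl,cramer}). Let us list some immediate consequences.
\begin{itemize}
\item By Fubini's theorem, the bounds hold for Lebesgue almost every right-angled polygon of a given combinatorial type. They also hold for almost every translation surface with respect to any probability measure invariant under the Teichm\"uller flow, in particular the Masur-Veech measure of any stratum.
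\item For every $\epsilon>0$, Hardy's bound $|R_{\tau}(E)|\leq E^{1/4+\epsilon}$ holds outside a set of energies of density zero.
\item If $L\leq E$ and $L/\ln^{\gamma}E\to\infty$, then the window $[E',E'+L)$ contains $(1+o(1))AL/4\pi$ levels for all $E'\in[E,2E]$ outside a set of measure $o(E)$.
\item The number of pairs of levels below $E$ at distance at most $1$ is $O(E\ln^{\gamma}E)$. The same bound holds for the sum of the squared multiplicities.
\end{itemize}
\textbf{Remark}. We have used the regular boundary condition at the vertices and vortices. Only finitely many angular channels admit other self-adjoint conditions. Any other extension therefore changes $N_{\tau}$ by a bounded amount, and (\ref{main1})--(\ref{main2}) remain valid for it.

\section{Discussion}
We have bounded the level fluctuations of almost every billiard in our class by the orders predicted by periodic orbit theory, up to logarithms. No orbit had to be followed for a long time. Apart from the constant $W_0$, diffraction entered only through the integer $n_0$ in (\ref{rank}).

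Several questions are left open. We have not proved the asymptotic linear law for $\Sigma^2$ with the coefficient computed in \cite{bgs}, nor a matching lower bound for an individual non-integrable billiard. The coefficient depends on the values of the fluxes, which the rank estimate ignores. To reach it one would have to evaluate the functions $S_I$, rather than bound them.

The stretch is essential to the proof, since it supplies the second variable in (\ref{support}). For this reason we obtain nothing for one prescribed billiard. Rational polygons with other angles are also excluded, as stretching destroys the reflection symmetries of their unfoldings. The relation (\ref{rank}) does hold on these unfoldings, and it would be interesting to exploit it without a deformation parameter.

\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix A}
Here we prove (\ref{leaf}). Let $I$ be a leaf with left endpoint $c$, and let $n_I(\kappa)$ be the number of eigenvalues of $P_IGP_I$ exceeding $\kappa^{-2}$. For $a\in\Omega$, the pencil (\ref{mi}), considered on all of $\mathrm{Ran}\,P_I$, differs in norm by $O(1/k)$ from $\mu-k^2P_IGP_I$, where $\mu=\alpha(1-c)+\beta c$. Hence
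\[
n_I\bigl(k\mu^{-1/2}-C\bigr)\leq N_I(a)\leq n_I\bigl(k\mu^{-1/2}+C\bigr).
\]
By the variational principle, $n_I(\kappa)\lesssim1+\kappa^2$. Both estimates (\ref{leaf}) will thus follow if we show that
\begin{equation}\label{goal}
n_I(\kappa+1)-n_I(\kappa)\preceq m_I
\end{equation}
for all $\kappa\lesssim k$ exceeding a large constant.

The left side of (\ref{goal}) is the dimension of a spectral subspace of $P_IGP_I$. Let $u$ belong to this subspace. We impose $\preceq m_I$ linear conditions on $u$ and deduce that $u=0$.

First we require $(1-P_I)\tilde Gu=0$. This amounts to $O(\ln^3k)$ conditions, since each ancestor of $I$ contributes one block of rank $O(\ln^2k)$. Then $\|(1-P_I)Gu\|_1\lesssim k^{-10}\|u\|_1$, and so
\[
\|(1-\kappa^2G)u\|_1+\|(T-c)u\|_1\lesssim\kappa^{-1}\|u\|_1 .
\]
Pairing $(1-\kappa^2G)u$ with $u$ gives $\|\nabla u\|\lesssim\kappa\|u\|$. Set
\[
f=(T-c\kappa^2G)u,\qquad g=\bigl(1-T-(1-c)\kappa^2G\bigr)u .
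\]
Then $\|\nabla f\|+\|\nabla g\|\lesssim\|u\|$. By (\ref{tg}), one has on $X\backslash Z$
\begin{equation}\label{two}
(\partial_y^2+c\kappa^2)u=\Delta f,\qquad \bigl(\partial_x^2+(1-c)\kappa^2\bigr)u=\Delta g .
\end{equation}
The density $\mathcal E=|u|^2+\kappa^{-2}|\nabla u|^2+|\nabla f|^2+|\nabla g|^2$ satisfies $\int_X\mathcal E\lesssim\|u\|^2$.

Let $\eta$ be a small constant. Cut the disks of radius $\eta/\kappa$ around the points of $Z$ into quarter-disks. The bundle is trivial on each of them, and we require that $u$ have zero mean there. By the Poincar\'e inequality, these disks contribute at most $C\eta^2\|u\|^2$ to $\|u\|^2$. Fix $\eta$ so that $C\eta^2\leq\frac13$.

The rest of $X$ has a Whitney covering by the concentric halves of $O(\ln\kappa)$ axis-parallel squares $Q\subset X\backslash Z$. These squares have bounded overlap, and their sides $b$ satisfy $\kappa^{-1}\lesssim b\lesssim1$. Take $\zeta\in C_0^{\infty}(Q)$, equal to $1$ on the half-square, with $|\nabla^j\zeta|\lesssim b^{-j}$ for $j\leq2$. Put $v=\zeta u$ and $e_Q^2=\int_Q\mathcal E$. Then $\|\nabla v\|\lesssim\kappa e_Q$, and (\ref{two}) gives
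\begin{equation}\label{local}
(\partial_y^2+c\kappa^2)v=\mathrm{div}\,F_1+F_0,\qquad \|F_1\|\lesssim e_Q,\quad \|F_0\|\lesssim\kappa b^{-1}e_Q .
\end{equation}
A similar equation holds in the variable $x$.

Expand $v$ in a Fourier series on $Q$, with frequencies $\xi\in(2\pi/b)\Zb^2$. For a large constant $\Lambda$, we require the vanishing of the coefficients for which
\begin{equation}\label{bad}
|\xi_2^2-c\kappa^2|\leq\Lambda^2\kappa/b\qquad\text{and}\qquad|\xi_1^2-(1-c)\kappa^2|\leq\Lambda^2\kappa/b .
\end{equation}
The first inequality confines $\xi_2$ to two intervals of length
\[
O_{\Lambda}\bigl(\min(b^{-1}c^{-1/2},\,\kappa^{1/2}b^{-1/2})\bigr),
\]
which contain $O_{\Lambda}(\min(c^{-1/2},k^{1/2}))$ frequencies. The same holds for $\xi_1$ with $1-c$ in place of $c$. One of the numbers $c$, $1-c$ is at least $\frac12$, so we have imposed $O_{\Lambda}(m_I)$ conditions per square.

The coefficients with $|\xi|>\Lambda\kappa$ contribute $O(e_Q/\Lambda)$ to $\|v\|$, by the gradient bound. Every other non-zero coefficient violates one of the inequalities (\ref{bad}). By (\ref{local}) and its analogue in $x$, these coefficients contribute at most a constant times
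\[
\frac{\Lambda\kappa+\kappa/b}{\Lambda^2\kappa/b}\;e_Q\lesssim\frac{e_Q}{\Lambda}\,.
\]
Summing over the squares, we find $\|u\|^2\leq(\frac13+C\Lambda^{-2})\|u\|^2$. For large $\Lambda$ this forces $u=0$, which proves (\ref{goal}).

\renewcommand{\theequation}{B.\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix B}
To estimate the low frequencies of $\Rc$ we need the classical short-time trace formula (cf.~\cite{fedosov}). We recall its proof, since vortices are present. Let $E_j$ be the levels of the stretched billiard, with $\tau$ in a compact set. There is $t_0>0$ such that
\begin{equation}\label{trace}
\sum_jf\bigl(\sqrt{E_j}\bigr)=\frac A{2\pi}\int_0^{\infty}\!f(\kappa)\,\kappa\,d\kappa\mp\frac{\ell_{\tau}}{4\pi}\int_0^{\infty}\!f(\kappa)\,d\kappa+W_0f(0)
\end{equation}
for every even Schwartz function $f$ with $\mathrm{supp}\,\hat f\subset(-t_0,t_0)$.

Indeed, by finite propagation speed, the diagonal of the kernel whose trace is being computed coincides locally with that of a plane, a half-plane, a cone or a sector. Subtract the free term everywhere. Subtract also the image term of each side, on the thin rectangle based on that side. These rectangles lie in the polygon because all its angles are at least $\pi/2$. The subtracted expressions integrate to the first two terms of (\ref{trace}).

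What remains is supported near the vertices and vortices, and can be integrated over the corresponding infinite cones and sectors. Each such integral is invariant under dilations of $f$. It thus defines an even distribution in $\hat f$ that is homogeneous of degree zero, hence constant, and so the integral is a multiple of $f(0)$. The multiple depends only on the angle, the flux and the boundary condition. Stretching changes none of these, so $W_0$ is independent of $\tau$. For a vortex, this is the concentration of the induced density of states at $E=0$, discussed in \cite[Section~5]{lisovyy}.

Let $\varrho_{\tau}(\kappa)$ be the odd extension of $R_{\tau}(\kappa^2)-W_0$ from $\kappa>0$ to the real line. Formula (\ref{trace}) says that $t\hat\varrho_{\tau}(t)=0$ for $|t|<t_0$. As $\hat\varrho_{\tau}$ is odd, it vanishes on this interval. Moreover, $|\varrho_{\tau}(\kappa)|\lesssim1+\kappa^2$. In the coordinates (\ref{coord}),
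\begin{equation}\label{low}
\hat\Rc(p)=\int d\tau\int\varrho_{\tau}(ks)\,\phi_{\tau}(s)\,e^{-i\lambda/s^2}\,ds,\qquad \lambda=p_1e^{\tau}+p_2e^{-\tau},
\end{equation}
where $\tau$ runs over a compact set and the functions $\phi_{\tau}$ form a bounded family in $C_0^{\infty}(0,\infty)$.

Apply Parseval's formula to the inner integral. It pairs $\hat\varrho_{\tau}(t)$ with
\[
\int\phi_{\tau}(s)\,e^{i(kts-\lambda/s^2)}\,ds .
\]
Let $|p|\leq\sigma k$ with $\sigma$ small. For $|t|\geq t_0/2$ the derivative of the phase is at least $k|t|/2$ in modulus. The last integral and each of its $t$-derivatives then decay faster than any power of $k|t|$. The distributions $\hat\varrho_{\tau}$ are uniformly tempered and supported in $|t|\geq t_0$. Hence (\ref{low}) decays faster than any power of $k$, uniformly for $|p|\leq\sigma k$. In particular, $\|(1-\Pi)\Rc\|\lesssim1$.

\begin{thebibliography}{99}
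\bibitem{anderson} R. F. V. Anderson, \textit{The Weyl functional calculus}, J. Funct. Anal.~\textbf{4}, (1969), 240--267.
\bibitem{bt} B. Beckermann, A. Townsend, \textit{On the singular values of matrices with displacement structure}, SIAM J. Matrix Anal. Appl.~\textbf{38}, (2017), 1227--1248.
\bibitem{berry} M. V. Berry, \textit{Semiclassical theory of spectral rigidity}, Proc. Roy. Soc. London~\textbf{A400}, (1985), 229--251.
\bibitem{bl} P. M. Bleher, J. L. Lebowitz, \textit{Variance of number of lattice points in random narrow elliptic strip}, Ann. Inst. H. Poincar\'e Probab. Statist.~\textbf{31}, (1995), 27--58.
\bibitem{bgs} E. Bogomolny, O. Giraud, C. Schmit, \textit{Periodic orbits contribution to the 2-point correlation form factor for pseudo-integrable systems}, Comm. Math. Phys.~\textbf{222}, (2001), 327--369; preprint \texttt{nlin/0101008}.
\bibitem{cramer} H. Cram\'er, \textit{\"Uber zwei S\"atze des Herrn G. H. Hardy}, Math. Z.~\textbf{15}, (1922), 201--210.
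\bibitem{cms} A. Criner, G. M\aa rdby, J. Shapiro, \textit{Asymptotics for Riesz means of integrable polygons}, preprint \texttt{arXiv:2611.29481}.
\bibitem{emm} A. Eskin, G. Margulis, S. Mozes, \textit{Quadratic forms of signature $(2,2)$ and eigenvalue spacings on flat 2-tori}, Ann. Math.~\textbf{161}, (2005), 679--725.
\bibitem{fedosov} B. V. Fedosov, \textit{Asymptotic formulas for the eigenvalues of the Laplacian in the case of a polygonal region}, Soviet Math. Dokl.~\textbf{4}, (1963), 1092--1096.
\bibitem{forni} G. Forni, \textit{Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus}, Ann. Math.~\textbf{146}, (1997), 295--344.
\bibitem{fl} R. L. Frank, S. Larson, \textit{Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains}, preprint \texttt{arXiv:2407.11808}.
\bibitem{giraud} O. Giraud, \textit{Periodic orbits and semiclassical form factor in barrier billiards}, Comm. Math. Phys.~\textbf{260}, (2005), 183--201; preprint \texttt{nlin/0503067}.
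\bibitem{hackbusch} W. Hackbusch, \textit{A sparse matrix arithmetic based on $\mathcal H$-matrices. Part~I}, Computing~\textbf{62}, (1999), 89--108.
\bibitem{heinavaara} O. Hein\"avaara, \textit{Tracial joint spectral measures}, preprint \texttt{arXiv:2310.03227}.
\bibitem{hiw} S. Hofmann, A. Iosevich, D. Weidinger, \textit{Lattice points inside random ellipsoids}, Michigan Math. J.~\textbf{52}, (2004), 13--21.
\bibitem{ivrii} V. Ivrii, \textit{100 years of Weyl's law}, Bull. Math. Sci.~\textbf{6}, (2016), 379--452; preprint \texttt{arXiv:1608.03963}.
\bibitem{kms} D. V. Kosygin, A. A. Minasov, Ya. G. Sinai, \textit{Statistical properties of the spectra of Laplace-Beltrami operators on Liouville surfaces}, Russian Math. Surveys~\textbf{48}:4, (1993), 1--142.
\bibitem{lisovyy} O. Lisovyy, \textit{Aharonov-Bohm effect on the Poincar\'e disk}, J. Math. Phys.~\textbf{48}, (2007), 052112.
\bibitem{mr} J. Marklof, Z. Rudnick, \textit{Almost all eigenfunctions of a rational polygon are uniformly distributed}, J. Spectral Theory~\textbf{2}, (2012), 107--113; preprint \texttt{arXiv:1111.3583}.
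\bibitem{palmer} J. Palmer, \textit{Tau functions for the Dirac operator in the Euclidean plane}, Pacific J. Math.~\textbf{160}, (1993), 259--342.
\bibitem{pt} Y. N. Petridis, J. A. Toth, \textit{The remainder in Weyl's law for random two-dimensional flat tori}, Geom. Funct. Anal.~\textbf{12}, (2002), 756--775.
\bibitem{rb} P. J. Richens, M. V. Berry, \textit{Pseudointegrable systems in classical and quantum mechanics}, Physica~\textbf{D2}, (1981), 495--512.
\bibitem{sarnak} P. Sarnak, \textit{Values at integers of binary quadratic forms}, CMS Conf. Proc.~\textbf{21}, (1997), 181--203.
\bibitem{smj} M. Sato, T. Miwa, M. Jimbo, \textit{Holonomic quantum fields III}, Publ. RIMS~\textbf{15}, (1979), 577--629.
\bibitem{sommerfeld} A. Sommerfeld, \textit{Mathematische Theorie der Diffraction}, Math. Ann.~\textbf{47}, (1896), 317--374.
\bibitem{vassiliev} D. G. Vassiliev, \textit{Two-term asymptotics of the spectrum of a boundary value problem in the case of a piecewise smooth boundary}, Soviet Math. Dokl.~\textbf{33}, (1986), 227--230.
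\bibitem{watson} G. N. Watson, \textit{A treatise on the theory of Bessel functions}, Cambridge University Press, (1944).
\end{thebibliography}
\end{document}
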